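\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{namedthm}{Theorem}
\renewcommand{\thenamedthm}{\Alph{namedthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\qdist}{\mathrm{qdist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\CSS}{\mathrm{CSS}}
\newcommand{\Gap}{\mathrm{GapQDist}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\QP}{\mathsf{QP}}
\newcommand{\SUBEXP}{\mathsf{SUBEXP}}
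\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\eps}{\varepsilon}

\title{Hardness of Approximating Quantum Code Distance\\ Within $N/(\log N)^{O(\log\log N)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distance of a stabilizer code of block length $N$ can be approximated within a factor $N/\log N$ in polynomial time. Recent work shows that an additive error $\alpha N$ is hard to achieve, and implies the same for a factor $N^{1-\eps}$. We close most of the remaining gap.

Unless $\NP$ has subexponential-time algorithms, no polynomial-time algorithm distinguishes CSS codes on $N$ qubits of distance at most $2^{O((\log\log N)^2)}$ from those of distance $\Omega(N)$. This holds with a single logical qubit, and also at constant rate. For qudits made of at most $N^{\eps}$ qubits each, the lower threshold drops to $(\log N)^{O(1)}$, which is optimal up to the exponent. All reductions are deterministic and many-one. The main step multiplies the gap of a nearest codeword instance by a large factor while only doubling its length.
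\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Two basic questions can be asked about a binary linear code of length $M$. The nearest codeword problem (NCP) asks how far a given vector is from the code. The minimum distance problem (MDP) asks for the weight of a lightest nonzero codeword. Both are $\NP$-hard \cite{BMvT78,Var97}, and both stay hard for every constant approximation factor \cite{ABSS97,DMS03}. Polynomial factors were reached only this year. OpenAI \cite{Ope26} proved that NCP is $\NP$-hard to approximate within $M^{1/200}$, and Song \cite{Son26} raised this to $M^{1-\eps}$ for every constant $\eps>0$; see also Gao \cite{Gao26}. Hair and Sahai \cite{HS26} then obtained $M^{1-\eps}$ for MDP.

The quantum counterpart concerns a stabilizer code $Q$ with $N$ physical and $\kappa$ logical qubits. Its distance $\qdist(Q)$ is the least weight of a Pauli operator that preserves the code space and acts nontrivially on it. Kapshikar and Kundu \cite{KK23} showed that computing it is $\NP$-hard. Their reduction, and a second one by Grigorescu, Jha and Samperton \cite{GJS25}, give an additive gap of order $\sqrt N$. Kapshikar \cite{Kap26} raised the gap to $\alpha N$ for a constant $\alpha>0$, using randomized reductions or a circuit hypothesis. Ostrovsky \cite{Ost26} proved a linear gap under deterministic Karp reductions.

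A linear additive gap says that distance at most $t$ cannot be told apart from distance above $t+\alpha N$. It leaves open how small $t$ can be, and this is what determines the multiplicative approximability. Ostrovsky's construction doubles the classical distance and has linear length, so together with \cite{HS26} it gives hardness within $N^{1-\eps}$. This is the strongest bound that we know of in the literature. On the other side, a simple algorithm handles $t=O(\log N)$ and achieves the factor $N/\log N$ (Proposition~\ref{prop:alg}).

We show that the linear gap remains hard when $t$ is as small as $(\log N)^{O(\log\log N)}$. Thus even a code with an extremely light logical operator can look, to an efficient algorithm, like an asymptotically good code.

\subsection{Our results}

We fix $\delta:=1/43200$ throughout; no constant in this paper is optimized. We write $\SUBEXP:=\bigcap_{\eta>0}\DTIME(2^{n^\eta})$. The promise problem $\Gap_t$ asks to distinguish CSS codes with $\qdist(Q)\le t(N)$ from those with $\qdist(Q)\ge\delta N$.

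\begin{namedthm}[qubits]\label{thm:A}
Unless $\NP\subseteq\SUBEXP$, there is a constant $C$ such that $\Gap_t\notin\PP$ for
\[
 t(N)=2^{C(\log\log N)^2}.
\]
This holds for codes with $\kappa=1$, and also for codes with $\kappa\ge\delta N$. In particular, $\qdist$ has no polynomial-time approximation within $N/2^{(C+1)(\log\log N)^2}$.
\end{namedthm}

The reduction runs in subexponential time. It cannot run in polynomial time unless $\NP\subseteq\SUBEXP$, because $\Gap_t$ can be solved in time $2^{O(t)}\poly(N)$. The same point is made for MDP in \cite[Obs.~1.7]{HS26}.

Our second result allows each of the $N$ sites to be a qudit consisting of $m$ qubits. Weight then counts sites. The $N/\log N$ algorithm works for every $m$, and here we match it up to the power of the logarithm.

\begin{namedthm}[qudits]\label{thm:B}
Fix $\eps\in(0,1)$. Unless $\NP\subseteq\SUBEXP$, there is a constant $C$ such that $\Gap_t\notin\PP$ for $t(N)=(\log N)^C$, on codes with $m\le N^\eps$. In particular, the distance of such codes has no polynomial-time approximation within $N/(\log N)^{C+1}$.
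\end{namedthm}

The reduction behind Theorem~\ref{thm:A} has a free size parameter. Other settings of it need weaker assumptions.

\begin{namedthm}[weaker assumptions]\label{thm:C}
Fix $\eps\in(0,1)$. The following hold on qubits, for $\kappa=1$ and also for $\kappa\ge\delta N$.
\begin{enumerate}[(a)]
\item For $t(N)=2^{(\log N)^\eps}$, $\Gap_t\notin\PP$ unless $\NP\subseteq\QP:=\DTIME(2^{(\log n)^{O(1)}})$.
\item For $t(N)=N^\eps$, $\Gap_t$ is $\NP$-hard under a Karp reduction that maps formulas of size $n$ to codes of length $n^{O(\eps^{-1}\log(2/\eps))}$.
\end{enumerate}
\end{namedthm}

The factor $N^{1-\eps}$ in part~(b) is known, as explained above. What is new there is the output length. For NCP, Song's reduction has length $n^{\Theta(1/\eps^2)}$, and so does Gao's refinement of it \cite{Gao26}. The case $\kappa=1$ also shows that no $2^{O(\kappa)}\poly(N)$-time algorithm computes $\qdist$ unless $\PP=\NP$, a possibility left open in \cite[\S1.3]{Kap26}.

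\paragraph{The classical problem.}
The last step of our reduction starts from an NCP instance and preserves its value exactly. Theorems~\ref{thm:A} and~\ref{thm:C} therefore have classical versions. In particular, binary NCP cannot be approximated within $M/2^{O((\log\log M)^2)}$ in polynomial time unless $\NP\subseteq\SUBEXP$.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Result & Sites & Assumption & Gap\\
\midrule
\cite{Kap26} & qubits & $\NP\not\subseteq\mathsf{BPP}$ & additive $\alpha N$\\
\cite{Ost26} & qubits & $\PP\ne\NP$ & additive $\alpha N$\\
\cite{HS26} with \cite{Ost26} & qubits & $\PP\ne\NP$ & factor $N^{1-\eps}$\\
Theorem~\ref{thm:C}(a) & qubits & $\NP\not\subseteq\QP$ & $2^{(\log N)^\eps}$ versus $\delta N$\\
Theorem~\ref{thm:A} & qubits & $\NP\not\subseteq\SUBEXP$ & $2^{O((\log\log N)^2)}$ versus $\delta N$\\
Theorem~\ref{thm:B} & $m\le N^\eps$ & $\NP\not\subseteq\SUBEXP$ & $(\log N)^{O(1)}$ versus $\delta N$\\
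\midrule
Proposition~\ref{prop:alg} & any & none & $O(\log N)$ versus $\delta N$ is easy\\
\bottomrule
\end{tabular}
\caption{Earlier bounds and ours.}
\end{table}

\subsection{Technical overview}

We work with a linear code $C\subseteq\F_2^M$ and a linear functional $f$ on it, and ask for the lightest codeword with $f=1$. The pair \emph{encodes} a formula $\varphi$ of size $n$ if this weight is at most $t$ when $\varphi$ is satisfiable, and at least $G$ otherwise. We call $A=M/G$ the \emph{slack}. The goal is to make the slack small while keeping $t$ small, for $M$ far larger than $n$.

\subsubsection*{The starting point}
For any $r\le2^n$, there is an encoding with $t=\poly(n)$, $G=r$ and length at most $r^2\poly(n)$. It stores the first $r$ powers of a field element in a vector of weight $\poly(n)$, in such a way that the rank of their Hankel matrix is a lower bound on the weight. This construction is Song's \cite{Son26}, which builds on \cite{Ope26} and which we know through \cite{Gao26}. Its representation of powers is that of Parvaresh--Vardy codes \cite{PV05,GUV09}. We can afford to lose factors of $\poly(n)$, so we give a shortened proof that covers the whole range of $r$. The slack is still a power of $r$, and the rest of the reduction removes it.

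\subsubsection*{Spending the slack}
A classical way to increase the gap is to attach to every coordinate a copy of an inner instance, which must be paid for whenever that coordinate is $1$ \cite{ABSS97}. This multiplies the slacks as well. Our new step is to compress the codeword first, by a sparse linear map $\Phi$, and to attach the inner copies to the coordinates of $\Phi x$ while also keeping $x$.

If $x$ is dense, it already has more weight than we are asking for. If $x$ is sparse, then $\Phi x$ has at least half its weight, and each of these coordinates pays for an inner copy. The compression leaves room for all the copies, so the length only doubles. The slack falls from $A$ to $A^{1-\Omega(1)}$, and $t$ grows by a factor $\poly(n)$. After $O(\log\log M)$ rounds the slack is $\poly(n)$ and $t=n^{O(\log\log M)}$. Taking $\log M$ to be a small power of $n$ gives the bound in Theorem~\ref{thm:A}. The iteration is analogous to repeated extraction in the theory of extractors \cite{WZ99}.

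\subsubsection*{The compression map}
The map $\Phi$ must have column weight $\poly(n)$. It must also compress by a fixed power of $A$, even when $A$ is tiny compared with $M$. The encoding of powers gives a map with such columns, but it wastes a fixed power of its input length. We therefore place the coordinates on the edges of a spectral expander of degree $A^{\Theta(1)}$ and apply that map at each vertex, where the waste is only a small power of $A$. Localizing in this way follows expander codes \cite{SS96} and the construction of lossless expanders in \cite{CRVW02}.

\subsubsection*{Reaching a quantum code of linear distance}
On qubits, the distance amplification of Alon, Bruck, Naor, Naor and Roth \cite{ABNNR92} removes the last $\poly(n)$ of slack. On qudits, an extractor removes a slack as large as $N^{\Theta(\eps)}$, so a constant number of rounds suffices. Finally we add a host code with large distance and large dual distance, which makes all unintended logical operators heavy. The use of such a host is taken from Ostrovsky \cite{Ost26}. We adapt it from MDP to NCP by turning the codewords with $f=0$ into stabilizers.

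\subsection{Discussion and open problems}

\paragraph{A polylogarithmic threshold on qubits.}
We do not reach $N/(\log N)^{O(1)}$ on qubits. Each round costs a factor $\poly(n)$, since each active inner copy carries a whole satisfying assignment, and we use about $\log\log N$ rounds. A better bound by this method would need fewer rounds, or inner copies that share this cost.

\paragraph{Restricted codes.}
Our stabilizer generators are dense, so we obtain nothing for LDPC codes. We also do not control the weight of codewords with $f=0$. The output codes may thus be degenerate, and the proof does not cover classical MDP.

\paragraph{The constant.}
We have not tried to find the largest $\delta$ for which Theorem~\ref{thm:A} holds.

\section{Preliminaries}

\subsection*{Notation}
\begin{itemize}
\item Logarithms are binary, and $0^0=1$.
\item For $x\in(\F_2^m)^M$, $\wt(x)$ is the number of nonzero blocks. Unless stated otherwise $m=1$, and this is the Hamming weight.
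\item Duals are taken with respect to the standard inner product on bits. Codes are given by bases, and all algorithms are deterministic.
\end{itemize}

\subsection{Stabilizer and CSS codes}

A stabilizer code on $N$ sites of $m$ qubits each is a stabilizer code on $Nm$ qubits in which the weight of a Pauli operator is the number of sites it touches. This is the usual additive model for qudits of dimension $2^m$. A \emph{logical operator} is a Pauli operator that commutes with the stabilizer and is not in it, up to phase. The distance is the least weight of a logical operator.

For subspaces $V_0\subsetneq V_1\subseteq(\F_2^m)^N$, let $\CSS(V_0,V_1)$ be the code stabilized by $Z(v)$ for $v\in V_0$ and by $X(u)$ for $u\in V_1^\perp$.

\begin{fact}\label{fact:css}
The code $\CSS(V_0,V_1)$ has $\dim V_1-\dim V_0$ logical qubits. Its distance is the least weight of a vector in $(V_1\setminus V_0)\cup(V_0^\perp\setminus V_1^\perp)$.
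\end{fact}

Facts~\ref{fact:css}, \ref{fact:lin} and~\ref{fact:power} are standard, and are proved in Appendix~\ref{app:standard}.

\subsection{The problems}

\begin{problem}[$\Gap_t$]\leavevmode
\begin{description}
\item[\textnormal{INSTANCE:}] generators of a CSS code $Q$ on $N$ sites, with $\kappa\ge1$.
\item[\textnormal{YES:}] $\qdist(Q)\le t(N)$.
\item[\textnormal{NO:}] $\qdist(Q)\ge\delta N$.
\end{description}
\end{problem}

We only consider $t(N)=o(N)$ in our hardness results, and $N$ large enough that the two cases are disjoint. The following algorithm is the standard partition argument; compare the NCP algorithm of Berman and Karpinski \cite{BK02}.

\begin{proposition}\label{prop:alg}
For every integer $\gamma\ge1$, a logical operator of weight at most $\gamma\cdot\qdist(Q)$ can be found in time $2^{\lceil N/\gamma\rceil}\poly(Nm)$. In particular, $\Gap_t$ can be solved in time $2^{O(t)}\poly(Nm)$.
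\end{proposition}

\begin{proof}
Split the sites into $\lceil N/\gamma\rceil$ groups of size at most $\gamma$. For each union of groups, use Gaussian elimination to find a logical operator supported on it, if there is one. Output the lightest operator found. A lightest logical operator meets at most $\qdist(Q)$ groups, and their union has at most $\gamma\cdot\qdist(Q)$ sites. For the last claim take $\gamma=\max\{1,\lfloor\delta N/(2t)\rfloor\}$.
\end{proof}

\begin{definition}[pointed code]
A \emph{pointed code} of length $M$ is a subspace $C\subseteq(\F_2^m)^M$ with a linear map $f\colon C\to\F_2$. Its \emph{value} is
\[
 \nu(C,f):=\min\{\wt(x):x\in C,\ f(x)=1\},
\]
which is $\infty$ if $f=0$.
\end{definition}

If $f(y)=1$, then $\nu(C,f)$ is the distance from $y$ to $\ker f$. For $m=1$, computing the value is therefore exactly NCP.

\begin{definition}[encoding]
An \emph{$(M,t,G)$-encoding} of a formula $\varphi$, where $1\le G\le M$, is a pointed code of length $M$ with $\nu\le t$ if $\varphi$ is satisfiable and $\nu\ge G$ otherwise. Its \emph{slack} is $M/G$.
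\end{definition}

We can always increase the length of an encoding by appending zero coordinates.

\subsection{Satisfiability and parameters}\label{sec:params}

The \emph{size} $n$ of a 3-CNF formula is one plus its number of variables plus its number of clauses.

\begin{fact}\label{fact:lin}
From a formula $\varphi$ of size $n$ one can compute, in polynomial time, a system $\mathcal E$ of homogeneous linear equations over $\F_2$ in the entries of an $n\times n$ matrix $X$, with the following properties. The system includes $X_{ij}=X_{ji}$ for all $i,j$. The formula is satisfiable if and only if $xx^\top$ solves $\mathcal E$ for some $x\in\F_2^n$ with $x_1=1$.
\end{fact}

The following parameters depend only on $n$, and all are polynomial in $n$. Let $g$ be the least power of two with $g\ge2n^2$, and put
\[
 h:=g^{34},\qquad q:=g^{35},\qquad P:=40\,n^2q^4 .
\]
By padding $\varphi$, we assume that $n$ is large enough that $P\le2^{n/2}$. Let $K:=\F_q$, and let $F:=K(\zeta)$ be an extension of degree $n$. These fields can be constructed in time $\poly(n)$ \cite{Sho90}.

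Our only complexity assumptions are $\PP\ne\NP$, $\NP\not\subseteq\QP$ and $\NP\not\subseteq\SUBEXP$. We do not use ETH or its strengthenings, recent refutations of which are mentioned in \cite{HS26}.

\subsection{Results from earlier work}

\begin{fact}[expanders]\label{fact:exp}
Let $s\ge1$, let $\theta\ge2$ be a power of two, and put $V=s^2$ and $b=\theta^{18}$. In time $\poly(V,b)$ one can construct a $b$-regular bipartite multigraph with $V$ vertices on each side, such that for all left sets $S$ and right sets $T$ the number $e(S,T)$ of edges between them satisfies
\[
 \Bigl|\,e(S,T)-\frac{b|S||T|}{V}\Bigr|\le\frac b\theta\sqrt{|S||T|}.
\]
\end{fact}

Indeed, the Gabber--Galil graph on $\mathbb Z_s^2$ is $8$-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$ \cite[Thm.~8.2]{HLW06}. Since $(5\sqrt2/8)^6<1/2$, it suffices to take the bipartite double cover of its $(6\log\theta)$-th power and apply the expander mixing lemma \cite[Lem.~2.5]{HLW06}.

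\begin{fact}[dual-good codes; Shpilka and Guruswami {\cite[Thm.~4]{Shp09}}]\label{fact:dual}
For every $j\ge1$ there is a binary linear code $D_j$ of length $n_j=42\cdot8^{j+1}$ and dimension $n_j/2$, constructible in time $\poly(n_j)$, such that $D_j$ and $D_j^\perp$ both have distance at least $n_j/30$.
\end{fact}

\begin{fact}[extractors {\cite[Thm.~1.5]{GUV09}}]\label{fact:ext}
Fix $\alpha\in(0,1)$. For all integers $1\le k\le u$ there is a polynomial-time computable map $E\colon\{0,1\}^u\times[\Delta]\to\{0,1\}^e$, with $e=\lceil(1-\alpha)k\rceil$ and $\Delta=u^{O(1)}$, such that $|E(S\times[\Delta])|\ge2^{e-1}$ whenever $|S|\ge2^k$.
\end{fact}

This is the cited extractor with error $1/2$. We use only the size of the support of its output.

\begin{fact}[power sums]\label{fact:power}
Let $R=\sum_{i\le d}c_iX^i\in F[X]$ be monic of degree $d\ge1$. Let $s_0,s_1,\ldots\in F$ satisfy $\sum_ic_is_{i+j}=0$ for all $j\ge0$, and $s_{2j}=s_j^2$ for all $j<d$. Then there is a set $Z$ of roots of $R$ in the algebraic closure $\overline F$ such that $s_j=\sum_{z\in Z}z^j$ for all $j\ge0$.
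\end{fact}

\section{An encoding with polynomial slack}\label{sec:base}

This section gives the form of Song's construction \cite{Son26,Gao26} that we need. We state its algebraic core separately, because we use it twice: parts (a) and~(c) give the starting encoding, and parts (a) and~(b) give the compression map of Section~\ref{sec:amp}.

\subsection{Sparse representations of powers}

\begin{lemma}[sparse powers]\label{lem:powers}
Let $2\le r\le2^n$. In time $\poly(n,r)$ one can construct a subspace $U\subseteq\F_2^L$ with $L\le q^2r^{35/34}$, and $\F_2$-linear maps $\mu_0,\dots,\mu_{r-1}\colon U\to F$ with $\mu_0(U)\subseteq\F_2$. There is also a map $\sigma\colon F\to U$, computable in time $\poly(n,r)$, such that the following hold.
\begin{enumerate}[(a)]
\item For all $z\in F$ and $0\le e<r$, we have $\wt(\sigma(z))=q$ and $\mu_e(\sigma(z))=z^e$.
\item If $S\subseteq F$ and $|S|\le r$, then $\wt\bigl(\sum_{z\in S}\sigma(z)\bigr)\ge|S|$.
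\item If $y\in U$ and $\wt(y)<r$, then there is a set $Z\subseteq\overline F$ with $|Z|\le\wt(y)$ and $\mu_e(y)=\sum_{z\in Z}z^e$ for all $0\le e<r$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Construction.} Let $k$ be least with $h^k\ge r$, so that $1\le k\le n$ and $h^k<hr$. The coordinates are the pairs $(p,w)\in K\times K^k$. Their number is
\[
 L=q^{k+1}=q\,(h^k)^{35/34}\le q\,(hr)^{35/34}=q^2r^{35/34}.
\]
For $z\in F$ and $0\le s<k$, let $\pi_{z,s}\in K[X]$ be the polynomial of degree below $n$ with $\pi_{z,s}(\zeta)=z^{h^s}$. Let $\sigma(z)$ be the indicator vector of the $q$ pairs
\[
 \bigl(p,\ (\pi_{z,0}(p),\dots,\pi_{z,k-1}(p))\bigr),\qquad p\in K.
\]

By Lagrange interpolation there are $\lambda_p\in F$ with $\pi(\zeta)=\sum_{p\in K}\lambda_p\pi(p)$ for every $\pi\in K[X]$ of degree below $q$. For $0\le i<r$ with base-$h$ digits $i_0,\dots,i_{k-1}$, write $w^{[i]}:=\prod_sw_s^{i_s}$. For $y\in\F_2^L$ define an $r\times r$ matrix over $F$ by
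\[
 T(y)_{ij}:=\sum_{p,w}y_{p,w}\,\lambda_p\,w^{[i]}w^{[j]},\qquad 0\le i,j<r .
\]
Each nonzero coordinate of $y$ contributes a matrix of rank at most one. Hence
\begin{equation}\label{eq:rank}
 \rank\,T(y)\le\wt(y).
\end{equation}
Let $U$ consist of those $y$ for which $T(y)_{ij}$ depends only on $i+j$, say $T(y)_{ij}=\mu_{i+j}(y)$, and for which $\mu_{2e}(y)=\mu_e(y)^2$ for all $0\le e<r$. These conditions are $\F_2$-linear, since squaring is additive. The case $e=0$ gives $\mu_0(y)\in\F_2$.

\smallskip\noindent
(a) The polynomial $\prod_s\pi_{z,s}^{\,i_s+j_s}$ has degree less than $2hkn\le2n^2h\le q$. So
\[
 T(\sigma(z))_{ij}=\prod_s\pi_{z,s}(\zeta)^{i_s+j_s}=z^{i+j}.
\]
This shows that $\sigma(z)\in U$ and that $\mu_e(\sigma(z))=z^e$.

\smallskip\noindent
(b) We have $T\bigl(\sum_{z\in S}\sigma(z)\bigr)=W^\top W$, where $W=(z^i)_{z\in S,\,0\le i<r}$. The Vandermonde matrix $W$ has rank $|S|$. Thus $W$ is surjective and $W^\top$ is injective, so $W^\top W$ has rank $|S|$. Now apply \eqref{eq:rank}.

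\smallskip\noindent
(c) Write $\mu_e$ for $\mu_e(y)$. By \eqref{eq:rank}, rows $0,\dots,\wt(y)$ of $T(y)$ are dependent. So there are $d\le\wt(y)$ and $c_0,\dots,c_d\in F$, with $c_d=1$, such that
\[
 \sum_{i\le d}c_i\mu_{i+j}=0\qquad(0\le j<r).
\]
If $d=0$, take $Z=\emptyset$. Otherwise extend $\mu_0,\dots,\mu_{d-1}$ by this recurrence to an infinite sequence $(s_j)$. Then $s_j=\mu_j$ for $j<r+d$. For $j<d$ we have $2j<r+d$, and so $s_{2j}=s_j^2$. Fact~\ref{fact:power} gives the set $Z$.
\end{proof}

\subsection{The starting encoding}

\begin{lemma}[starting encoding]\label{lem:base}
Given $\varphi$ and an integer $2\le r\le2^n$, one can construct an $(n^2q^2r^2,\ n^2q,\ r)$-encoding of $\varphi$ in time $\poly(n,r)$.
\end{lemma}

\begin{proof}
Fix $\omega_1,\dots,\omega_n\in F$ that are linearly independent over $\F_2$. A codeword is a tuple $y=(y_{ij})_{i,j\in[n]}$ of vectors in the space $U$ of Lemma~\ref{lem:powers}. Write $Y_e$ for the matrix $(\mu_e(y_{ij}))_{i,j}$. We impose two families of $\F_2$-linear conditions:
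\begin{enumerate}[(i)]
\item $Y_e$ solves the system $\mathcal E$ of Fact~\ref{fact:lin}, for $0\le e<r$;
\item $\sum_i\omega_iY_e[i,j]=Y_{e+1}[1,j]$, for all $j$ and $0\le e<r-1$.
\end{enumerate}
Put $f(y):=Y_0[1,1]\in\F_2$. The length is $n^2L\le n^2q^2r^2$, and we pad it to this value.

\smallskip\noindent
\emph{Satisfiable case.} Take $x$ as in Fact~\ref{fact:lin}, and put $z=\sum_i\omega_ix_i$ and $y_{ij}=x_ix_j\,\sigma(z)$. Then $Y_e=z^exx^\top$. Conditions (i) and (ii) hold, $f(y)=1$, and $\wt(y)\le n^2q$.

\smallskip\noindent
\emph{Unsatisfiable case.} We show that a codeword $y$ with $f(y)=1$ and $\wt(y)<r$ makes $\varphi$ satisfiable. Lemma~\ref{lem:powers}(c) gives a set $Z_{ij}$ for each $y_{ij}$. Their union $Z$ has at most $\wt(y)\le r-1$ elements. For $z\in Z$, let $B_z$ be the binary matrix with $B_z[i,j]=1$ exactly when $z\in Z_{ij}$. Then
\[
 Y_e=\sum_{z\in Z}z^eB_z\qquad(0\le e<r).
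\]
The vectors $(z^e)_{0\le e<r-1}$, for $z\in Z$, are linearly independent. So (i) and (ii) imply that each $B_z$ solves $\mathcal E$ and satisfies
\begin{equation}\label{eq:eigen}
 \sum_i\omega_iB_z[i,j]=z\,B_z[1,j]\qquad\text{for all }j .
\end{equation}
Since $Y_0[1,1]=1$, some $z$ has $B_z[1,1]=1$. Let $x$ be the first column of this $B_z$, so that $x_1=1$. The case $j=1$ of \eqref{eq:eigen} gives $z=\sum_i\omega_ix_i$. Substituting this into \eqref{eq:eigen} and using the independence of the $\omega_i$ gives $B_z[i,j]=x_iB_z[1,j]$. By symmetry, $B_z=xx^\top$. So $\varphi$ is satisfiable by Fact~\ref{fact:lin}.
\end{proof}

\section{Reducing the slack}\label{sec:amp}

This section contains the main step. All pointed codes in it have $m=1$.

\subsection{Compressing sparse vectors}

\begin{lemma}[compression]\label{lem:hash}
Let $\theta\ge4$ be a power of two with $\theta^{18}\le\min\{M,2^n\}$. In time $\poly(n,M)$ one can construct a linear map $\Phi\colon\F_2^M\to\F_2^B$, with $B\le40q^2M/\sqrt\theta$, such that
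\begin{enumerate}[(a)]
\item $\wt(\Phi x)\le2q\cdot\wt(x)$ for every $x$;
\item $\wt(\Phi x)\ge\wt(x)/2$ for every $x$ with $\wt(x)\le M/\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=\theta^{18}$ and $V=\lceil\sqrt{M/b}\,\rceil^2$. Since $b\le M$, we have $M\le Vb\le4M$. Take the graph of Fact~\ref{fact:exp}, and assign the $M$ coordinates to distinct edges. The remaining edges carry $0$.

Apply Lemma~\ref{lem:powers} with $r=4b/\theta=4\theta^{17}$, which is at most $b\le2^n$. At each vertex $v$, label the $b$ incident edges $e$ by distinct elements $z_{v,e}\in F$. This is possible because $|F|\ge2^n$. Define $\Phi x$ to be the concatenation, over all $2V$ vertices, of
\[
 (\Phi x)_v:=\sum_{e\ni v}x_e\,\sigma(z_{v,e}).
\]
Each piece has length $L\le q^2(4\theta^{17})^{35/34}\le5q^2b/\sqrt\theta$. Hence $B=2VL\le40q^2M/\sqrt\theta$. Every column of $\Phi$ has weight at most $2q$, which proves (a).

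For (b), let $X$ be the support of $x$, viewed as a set of edges. Call a vertex \emph{heavy} if it meets more than $r$ edges of $X$, and \emph{light} otherwise. The heavy vertices on the two sides form sets $S$ and $T$ of size at most $|X|/r$ each. By Fact~\ref{fact:exp},
\[
 e(S,T)\le\frac{b|X|^2}{Vr^2}+\frac{b|X|}{\theta r}
 =|X|\Bigl(\frac{\theta^2|X|}{16Vb}+\frac14\Bigr)\le\frac{|X|}2,
\]
where we used $|X|\le M/\theta^2\le Vb/\theta^2$. So at least half of the edges of $X$ have a light endpoint. At a light vertex $v$, Lemma~\ref{lem:powers}(b) shows that $\wt((\Phi x)_v)$ is at least the number of edges of $X$ at $v$. Summing over the light vertices proves (b).
\end{proof}

\subsection{One round}

\begin{lemma}[slack reduction]\label{lem:round}
Suppose we are given $\varphi$ and an $(M,t,G)$-encoding of it whose slack $A$ satisfies $(2P)^{216}\le A\le2^n$. In time $\poly(n,M)$ one can construct a $(2M,Pt,G')$-encoding of $\varphi$, with $G'\ge G$ and slack at most $A^{215/216}$.
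\end{lemma}

\begin{proof}
Let $(C,f)$ be the given encoding, and let $R$ be the largest power of two with $R^{108}\le A$. Then $R>A^{1/108}/2\ge P$. Put $\theta=R^6$. We have $\theta^{18}\le A\le\min\{M,2^n\}$, so Lemma~\ref{lem:hash} gives a map $\Phi$ with $B\le40q^2M/R^3$ outputs. Let $(C_0,f_0)$ be the encoding of Lemma~\ref{lem:base} with $r=R$. Define
\[
 C':=\bigl\{(x,y_1,\dots,y_B):\ x\in C,\ \ y_i\in C_0\text{ and }f_0(y_i)=(\Phi x)_i\text{ for all }i\bigr\},
\]
and $f'(x,y_1,\dots,y_B):=f(x)$.

\smallskip\noindent
\emph{Length.} The length is $M+B\,n^2q^2R^2\le M+MP/R\le2M$. We pad it to $2M$.

\smallskip\noindent
\emph{Satisfiable case.} Take $x\in C$ with $f(x)=1$ and $\wt(x)\le t$. Take $y\in C_0$ with $f_0(y)=1$ and $\wt(y)\le n^2q$. Put $y_i=(\Phi x)_i\cdot y$. By Lemma~\ref{lem:hash}(a), the total weight is at most $t+2qt\cdot n^2q\le Pt$.

\smallskip\noindent
\emph{Unsatisfiable case.} Consider a codeword with $f'=1$. Then $\wt(x)\ge G$. If $\wt(x)>M/\theta^2$, then $x$ alone has weight more than $GA/R^{12}\ge GR$. Otherwise Lemma~\ref{lem:hash}(b) gives at least $G/2$ indices $i$ with $f_0(y_i)=1$, and each such $y_i$ has weight at least $R$. In both cases the weight is at least $G':=GR/2$.

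\smallskip\noindent
\emph{Slack.} The new slack is $2M/G'=4A/R$. This is at least $1$, and it is less than $8A^{107/108}\le A^{215/216}$ because $A^{1/216}\ge8$.
\end{proof}

\subsection{Iteration}

\begin{proposition}\label{prop:iter}
Let $\ell$ be an integer with $2\log n\le\ell\le n/2$, and let $A^*\ge(2P)^{216}$. In time $2^{O(\ell)}$ one can construct an $(M,t,G)$-encoding of $\varphi$ with
\[
 2^\ell\le G\le M\le2^{O(\ell)},\qquad M/G<A^*,\qquad t\le n^{O(\log(2+\ell/\log A^*))}.
\]
The implied constants are absolute.
\end{proposition}

\begin{proof}
Start from Lemma~\ref{lem:base} with $r=2^\ell$, padded to length $P4^\ell$. The slack is $A_0=P2^\ell\le2^n$. Apply Lemma~\ref{lem:round} for as long as the slack is at least $A^*$. The slack only decreases, so the hypotheses of that lemma continue to hold.

If $J\ge1$ rounds are performed, then $\log A^*\le(215/216)^{J-1}\log A_0$. Also $\log A_0/\log A^*\le1+\ell/\log A^*$. Hence $J=O(\log(2+\ell/\log A^*))$. At the end, $t\le P^{J+1}$ and $M=2^JP4^\ell=2^{O(\ell)}$. Each round takes time polynomial in $M$.
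\end{proof}

\section{Hardness of the quantum minimum distance}

We first remove the remaining slack, separately for qubits and for qudits. We then pass to CSS codes and prove the theorems.

\subsection{Reaching linear weight}

Both constructions below apply an injective linear map to the code and carry the functional along with it.

\begin{lemma}[bits]\label{lem:bits}
An $(M,t,G)$-encoding with slack $A$ can be turned, in time $\poly(M)$, into an $(M',t',M'/60)$-encoding over bits, where $M\le M'\le(2A)^{O(1)}M$ and $t'\le(2A)^{O(1)}t$.
\end{lemma}

\begin{proof}
We use the construction of \cite{ABNNR92}. Let $V=\lceil\sqrt M\rceil^2\le4M$, and let $\theta$ be the least power of two with $\theta^2\ge8A$. Take the graph of Fact~\ref{fact:exp}, of degree $b=\theta^{18}=(2A)^{O(1)}$. Place a codeword $x$, padded with zeros, on the left vertices. Each right vertex collects the $b$ bits at the other ends of its edges. It encodes them, by an injective linear map, in the shortest code $D_j$ of Fact~\ref{fact:dual} with $n_j\ge2b$. Then $n_j\le16b$, the new length is $M'=Vn_j$, and weights grow by a factor of at most $bn_j$.

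Suppose the support $S$ of $x$ has size at least $G\ge V/(4A)$. Let $T$ be the set of right vertices with no neighbour in $S$. Since $e(S,T)=0$, Fact~\ref{fact:exp} gives $|T|\le V^2/(\theta^2|S|)\le V/2$. Every other right vertex contributes weight at least $n_j/30$. So the image has weight at least $M'/60$.
\end{proof}

\begin{lemma}[blocks]\label{lem:blocks}
Fix $\alpha\in(0,1)$. An $(M,t,G)$-encoding with slack $A$ and $G\ge2$ can be turned, in time $\poly(M)$, into an $(M',t\Delta,M'/4)$-encoding with blocks of $m$ bits, where
\[
 \Delta=(\log M)^{O(1)},\qquad G^{1-\alpha}\le M'\le4G,\qquad m\le3A\Delta G^\alpha .
\]
\end{lemma}

\begin{proof}
Take the map $E$ of Fact~\ref{fact:ext} with $u=\lceil\log M\rceil$ and $k=\lfloor\log G\rfloor$. Then $G^{1-\alpha}/2\le2^e\le G$. Make one bin for each string in $\{0,1\}^e$. For each coordinate $v$ and each $i\in[\Delta]$, put a copy of $x_v$ in bin $E(v,i)$.

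Cut each bin into blocks of
\[
 m:=\lceil M\Delta/2^e\rceil\le3A\Delta G^\alpha
\]
bits, padding its last block with zeros. This gives at most $2^e+M\Delta/m\le2^{e+1}$ blocks. Add zero blocks to reach $M':=2^{e+1}$.

A vector of weight at most $t$ makes at most $t\Delta$ blocks nonzero. A vector of weight at least $G$ makes at least $2^{e-1}=M'/4$ bins nonzero, and hence at least that many blocks.
\end{proof}

\subsection{From pointed codes to CSS codes}

\begin{lemma}[CSS embedding]\label{lem:css}
Let $(C,f)$ be a pointed code of length $M\ge4$ with blocks of $m$ bits and $f\ne0$, and let $0\le k\le M$. In time $\poly(Mm)$ one can construct a CSS code $Q$ on $N$ sites of $m$ qubits each, with
\[
 M\le N\le720M,\qquad \kappa=1+km,\qquad \qdist(Q)=\nu(C,f).
\]
\end{lemma}

\begin{proof}
Let $D$ be the shortest code of Fact~\ref{fact:dual} whose length $n_j$ is at least $90M$. Then $n_j\le720M$, and both $D$ and $D^\perp$ have distance at least $3M$. Put $N=n_j-k$. Let $S_1$ be $D$ punctured at its last $k$ coordinates, and let $S_0\subseteq S_1$ be $D$ shortened at the same coordinates.

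Since $k<3M$, puncturing is injective on $D$, and the projection of $D$ to those $k$ coordinates is onto. So $\dim S_1-\dim S_0=k$. The code $S_0^\perp$ is the puncturing of $D^\perp$. Hence $S_1$ and $S_0^\perp$ both have distance at least $2M$.

For $S\subseteq\F_2^N$, write $S^{(m)}\subseteq(\F_2^m)^N$ for $m$ interleaved copies of $S$. Its distance in blocks equals the distance of $S$, and its dual is $(S^\perp)^{(m)}$. Place $C$ on the first $M$ sites, and define
\[
 V_1:=C+S_1^{(m)},\qquad V_0:=\ker f+S_0^{(m)},\qquad Q:=\CSS(V_0,V_1).
\]
Words of $C$ have weight at most $M$, so both sums are direct. This gives $\kappa=1+km$. It also gives $\nu:=\nu(C,f)\le M$.

We apply Fact~\ref{fact:css}. A vector in $V_0^\perp\setminus V_1^\perp$ is a nonzero element of $(S_0^\perp)^{(m)}$, so it has weight at least $2M$. A vector $c+s\in V_1$ with $s\ne0$ has weight at least $2M-M\ge\nu$. The remaining vectors of $V_1\setminus V_0$ are exactly the words $c\in C$ with $f(c)=1$, and their least weight is $\nu$.
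\end{proof}

\subsection{The reductions}

\begin{theorem}[reduction to qubit codes]\label{thm:qubit}
There is an absolute constant $c$ for which the following holds. Given a formula $\varphi$ of size $n$ and an integer $\ell$ with $2\log n\le\ell\le n/2$, one can construct in time $2^{O(\ell)}$ a CSS code $Q$ on $N\ge2^\ell$ qubits such that
\begin{enumerate}[(i)]
\item if $\varphi$ is satisfiable, then $\qdist(Q)\le n^{c\log(\ell/\log n)}$;
\item if $\varphi$ is unsatisfiable, then $\qdist(Q)\ge\delta N$.
\end{enumerate}
One can require either $\kappa=1$ or $\kappa\ge\delta N$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:iter} with $A^*=(2P)^{216}=n^{O(1)}$, and then Lemma~\ref{lem:bits}. Since $\ell/\log n\ge2$, the result is an $(M',t',M'/60)$-encoding with
\begin{equation}\label{eq:ncp}
 2^\ell\le M'\le2^{O(\ell)}\qquad\text{and}\qquad t'\le n^{c\log(\ell/\log n)}.
\end{equation}
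If its functional is zero, then $\varphi$ is unsatisfiable. In that case replace it by the repetition code of length $M'$ with its nonzero functional, which has value $M'$.

Now apply Lemma~\ref{lem:css} with $k=0$ or $k=M'$. In the unsatisfiable case, $\qdist(Q)\ge M'/60\ge N/43200$. For $k=M'$ we have $\kappa\ge N/720$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix either restriction on $\kappa$, and suppose that the stated problem is in $\PP$ for every $C$. Let $\eta\in(0,1)$, and apply Theorem~\ref{thm:qubit} with $\ell=\lceil n^\eta\rceil$, which is in range for large $n$. We have $\log n\le\eta^{-1}\log\ell$ and $\ell\le\log N$. So a satisfiable formula gives
\[
 \qdist(Q)\le2^{c\log n\log\ell}\le2^{(c/\eta)(\log\log N)^2}.
\]
The algorithm for $C=c/\eta$ then decides 3-SAT in time $2^{O(n^\eta)}$. Since $\eta$ was arbitrary, and every $\NP$ language reduces to 3-SAT in polynomial time, $\NP\subseteq\SUBEXP$.

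For the last claim, an approximation within $N/2^{(C+1)(\log\log N)^2}$ returns a value $o(N)$ on YES instances. It therefore solves $\Gap_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\alpha=\eps/4$. Let $\eta\in(0,1)$ and $\ell=\lceil n^\eta\rceil$. For large $n$ we may apply Proposition~\ref{prop:iter} with $A^*=2^{\alpha\ell}$. It gives an encoding with $G\ge2^\ell$, slack $A<G^\alpha$, and $t\le n^{O(\log(2+1/\alpha))}$.

Apply Lemma~\ref{lem:blocks}. Here $\Delta=\ell^{O(1)}$, so $3\Delta\le G^\alpha$ for large $n$, and $m\le G^{3\alpha}$. Treat a zero functional as in the proof of Theorem~\ref{thm:qubit}, and apply Lemma~\ref{lem:css}. The resulting code has $N\ge G^{1-\alpha}\ge2^{\ell/2}$ sites, and
\[
 m\le N^{3\alpha/(1-\alpha)}\le N^\eps .
\]
If $\varphi$ is unsatisfiable, its distance is at least $M'/4\ge\delta N$. If $\varphi$ is satisfiable, its distance is at most
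\[
 t\Delta\le n^{c_\eps}\le(2\log N)^{c_\eps/\eta}
\]
for a constant $c_\eps$ that depends only on $\eps$. The reduction takes time $2^{O(n^\eta)}$. So polynomial-time algorithms for every $C$ would give $\NP\subseteq\SUBEXP$. The approximation claim follows as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(a) Apply Theorem~\ref{thm:qubit} with $\ell=\lceil(\log n)^{2/\eps}\rceil$. The reduction takes quasi-polynomial time. For large $n$, the YES bound is at most
\[
 2^{c\,\ell^{\eps/2}\log\ell}\le2^{\ell^\eps}\le2^{(\log N)^\eps}.
\]

(b) Choose $a\ge2$ with $c\log(2a)\le\eps a$ and $a=O(\eps^{-1}\log(2/\eps))$. Apply Theorem~\ref{thm:qubit} with $\ell=\lceil a\log n\rceil$. The running time and the length are $n^{O(a)}$. The YES bound is at most $n^{c\log(2a)}\le n^{\eps a}\le N^\eps$.
\end{proof}

Stopping at the encoding in \eqref{eq:ncp}, with the same choices of $\ell$, proves Theorems~\ref{thm:A} and~\ref{thm:C} for binary NCP, with $1/60$ in place of $\delta$.

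\appendix
\section{Proofs of standard facts}\label{app:standard}

\begin{proof}[Proof of Fact~\ref{fact:css}]
The generators commute because $V_0\subseteq V_1$. There are $\dim V_0+Nm-\dim V_1$ independent ones, which gives the number of logical qubits. The operator $X(u)Z(v)$ commutes with the stabilizer exactly when $u\in V_0^\perp$ and $v\in V_1$. It lies in the stabilizer, up to phase, exactly when $u\in V_1^\perp$ and $v\in V_0$. Its weight is at least $\max\{\wt(u),\wt(v)\}$. So the least weight of a logical operator is attained with $u=0$ or with $v=0$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:lin}]
Repeat literals so that every clause has exactly three. Use the coordinate $x_1$ for the constant $1$, one coordinate for each variable, and one coordinate $u$ for each clause. When $x_1=1$, the negation of a literal is a linear form, either $x_i$ or $x_1+x_i$. For a clause whose negated literals are $a,b,c$, impose $x_1u+ab=0$ and $uc=0$. When $x_1=1$, these equations have a solution $u$ exactly when $abc=0$, that is, when the clause is satisfied. Expand them, replace each monomial $x_ix_j$ by $X_{ij}$, and add the symmetry equations.
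\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:power}]
Let $F'$ be the splitting field of $R$ over $F$. Let $\Lambda\colon F'[X]\to F'$ be the $F'$-linear map with $\Lambda(X^j)=s_j$. It vanishes on all multiples of $R$.

Since $R^2=\sum_ic_i^2X^{2i}$, the sequence $(s_{2j})_j$ satisfies the recurrence with coefficients $c_i^2$. So does $(s_j^2)_j$, by squaring the original recurrence. The two sequences agree in their first $d$ terms. Hence $s_{2j}=s_j^2$ for all $j\ge0$.

Write $R=\prod_z(X-z)^{d_z}$ over its distinct roots. Let $\iota_z$ be the corresponding idempotents of $F'[X]/(R)$, and put $\gamma_z=\Lambda(\iota_z)$. Choose a power $\rho$ of $|F'|$ with $\rho\ge d$. Then $(X-z)^\rho=X^\rho-z$, so $X^\rho\iota_z\equiv z\iota_z\pmod R$. Therefore, for all $j\ge0$,
\[
 s_j=s_j^\rho=s_{\rho j}=\sum_z\gamma_zz^j .
\]
The identity $s_{2j}=s_j^2$ now reads $\sum_z(\gamma_z+\gamma_z^2)(z^2)^j=0$ for all $j\ge0$. The elements $z^2$ are distinct, so $\gamma_z=\gamma_z^2$ for every $z$, by the invertibility of Vandermonde matrices. Take $Z=\{z:\gamma_z=1\}$.
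\end{proof}

\end{document}
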